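\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\Cat}{\mathcal C}
\newcommand{\En}{\mathcal E}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\onb}{onb}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Tree-like principal graphs and the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated rigid C$^*$-tensor category has the Haagerup property as soon as its fusion graph is quasi-isometric to a tree. In particular, every standard invariant whose principal graph is a tree has the Haagerup property. The graphs $A_n$ and $A_\infty$ give back the Temperley-Lieb-Jones case, due to Popa and Vaes and reproved by Brothier and Jones.
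\end{abstract}
\maketitle

\section{Introduction and main results}

The Haagerup property for the standard invariant of a subfactor goes back to Popa \cite{Po06}. Popa and Vaes expressed it in terms of multipliers on the bimodule category \cite{PV}. They established it for the Temperley-Lieb-Jones (TLJ) standard invariants, relying on the work of De Commer, Freslon and Yamashita on $SU_q(2)$ \cite{DFY}. Brothier and Jones derived the same result from annular representations \cite{BJ}, see also \cite{GJ}.

Further examples have come from free products, which cover the Fuss-Catalan invariants \cite{PV}, from free wreath products \cite{TW,Fr}, and from totally disconnected groups \cite{AV,Br}. These results start from a description of the category itself. We show that the large scale shape of the graph is enough.

\begin{theo}\label{theo:main}
Let $\Cat$ be a finitely generated rigid C$^*$-tensor category whose fusion graph is quasi-isometric to a tree. Then $\Cat$ has the Haagerup property.
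\end{theo}

\begin{coro}\label{coro:main}
Let $N\subset M$ be an extremal subfactor of finite index whose principal graph is a tree, or is quasi-isometric to a tree. Then its standard invariant has the Haagerup property.
\end{coro}

Nothing is assumed about the index, the generators or the relations, and the TLJ case is not used in the proof. By \cite{PV}, Theorem \ref{theo:main} also gives the central Haagerup property for the dual of any compact matrix quantum group whose fusion graph is quasi-isometric to a tree.

The hypothesis cannot be replaced by hyperbolicity, because there are infinite hyperbolic groups with property (T). Nor can it be replaced by planarity or quadratic growth, because $\operatorname{Rep}SU_q(3)$ has property (T) for $0<q<1$ \cite{Ar,PV}. We do not know whether bounded tree-width suffices.

For a free group, one counts the cuts that separate an element from the identity \cite{Ha}. This fails for TLJ, whose graph has one end. We show that the objects which cannot be cut stay near finitely many rays. Along each of these rays we round a Martin kernel to a field of projections. An integrality argument shows that the energy of this field grows at most linearly, and its normalized energy supplies the missing function of conditionally negative type.

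Several of the tools are borrowed. Fields and Martin kernels come from the boundary theory of tensor categories \cite{NY,Jo}, and the masses of cells from Ocneanu's connections \cite{Oc}. Proposition \ref{prop:flat} is a qualitative relative of the estimates on Jones-Wenzl projections in \cite{VV}. The link between the Haagerup property and proper cocycles in this setting is due to Popa, Shlyakhtenko and Vaes \cite{PSV}.

\section{Preliminaries}

\subsection{The fusion graph}

Our reference for rigid C$^*$-tensor categories is \cite{NT}. The category $\Cat$ is strict with irreducible unit $1$, and $I$ is a set of representatives of its irreducible objects. Tensor products of objects are written by juxtaposition. We write $b\prec Y$ if $b\in I$ occurs in $Y$, $N_Y^b$ for its multiplicity, and $\pi_b\in\End(Y)$ for the isotypic projection. Let $\onb(b,Y)$ be a maximal family of isometries $b\to Y$ with orthogonal ranges. We fix standard solutions $\sigma_Y:1\to Y\bar Y$ and $\tau_Y=\sigma_{\bar Y}$ of the conjugate equations. The categorical trace satisfies $\Tr(1_Y)=d(Y)$. For $W\subset I$, the set of irreducible summands of the objects $YwY'$, $w\in W$, is denoted by $YWY'$.

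Fix a generating object $X\cong\bar X$ containing $1$, and put $\delta=d(X)$. The \emph{fusion graph} has vertex set $I$, with $z\sim z'$ if $z'\prec zX$. Its quasi-isometry class does not depend on $X$. Let $\rho$ be its metric and let $|z|=\rho(1,z)=|\bar z|$. Then $\rho(a,b)=\min\{|y|: b\prec ay\}$. A \emph{prefix} of $z$ is a vertex on a geodesic from $1$ to $z$.

We use Frobenius reciprocity without mention. If $b\prec Yz$ or $b\prec zY$, then $d(Y)^{-1}\le d(b)/d(z)\le d(Y)$. Hence $Yz$ and $zY$ have at most $d(Y)^2$ irreducible summands. If $b\prec X^kz$, then $\big||b|-|z|\big|\le k$.

If $b\prec Yz$ and $z\sim z'$, then $b\prec Yz'X$, so $b\sim b'$ for some $b'\prec Yz'$. Thus any path $(z_i)$ starting at $z$ has a \emph{lift}, that is, a path $(b_i)$ starting at $b$ with $b_i\prec Yz_i$.

\subsection{Ends and tubes}

From now on the fusion graph is quasi-isometric to a tree. Let $(a|b)$ be the largest $n$ such that $a$ and $b$ are joined by a path inside $\{z:|z|\ge n\}$.

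\begin{lemma}
There is an integer $\kappa\ge1$ such that for all $a,b\in I$,
\begin{equation}\label{eq:tree}
0\le\rho(a,b)-\big(|a|+|b|-2(a|b)\big)\le\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Put $n=(a|b)$. A geodesic from $a$ to $b$ contains a vertex of length at most $n$, which gives the first inequality.

By the bottleneck property of quasi-trees (see \cite{Ma}), there is an integer $D$ such that any path joining the ends of a geodesic passes within $D$ of each of its vertices. Let $a',b'$ be prefixes of $a,b$ of length $n$. It suffices to show that $\rho(a',b')\le4D+2$, and we may assume $n>D$. Go from $1$ to $b'$ along a geodesic and then to $a'$ inside $\{|z|\ge n\}$. This path comes within $D$ of a prefix of $a'$ of length $n-D-1$. It must do so at a prefix of $b'$ of length at least $n-2D-1$, and the bound follows.
\end{proof}

An \emph{end} $\xi$ is a decreasing sequence of connected components $A_n(\xi)$ of the sets $\{|z|\ge n\}$. The set $S_n(\xi)=\{z\in A_n(\xi):|z|=n\}$ has diameter at most $\kappa$, and every path leaving $A_n(\xi)$ meets it. We fix a geodesic ray $(\xi_n)$ with $\xi_n\in S_n(\xi)$. Put $(z|\xi)=\max\{n:z\in A_n(\xi)\}$ and $(\xi|\eta)=\sup\{n:A_n(\xi)=A_n(\eta)\}$. For vertices and ends alike we have
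$$(a|c)\ge\min\{(a|b),(b|c)\}.$$
We write $z_n\to\xi$ if $(z_n|\xi)\to\infty$. The space of ends is compact, and every sequence going to infinity in $I$ has a subsequence converging to an end.

The \emph{depth} $\dep_\xi(z)=|z|-(z|\xi)$ is $1$-Lipschitz in $z$. The \emph{tube} $T_r(\xi)=\{z:\dep_\xi(z)\le r\}$ lies within distance $r+\kappa$ of the ray $(\xi_n)$, and $\xi$ is its only limit end. A subset of $I$ is \emph{narrow} if, up to a finite set, it is contained in finitely many tubes.

\begin{lemma}\label{lem:narrow}
For any end $\xi$ and any $k$, the set $X^k\{\xi_j:j\ge0\}$ is contained in finitely many tubes of the form $T_{2k}(\eta)$. Hence, if $W$ is narrow, then so is $X^kWX^k$.
\end{lemma}

\begin{proof}
Any $b\prec X^k\xi_j$ is the term $b_j$ of a lift $(b_i)$ of the whole ray. Since $|b_i|\ge i-k$, this lift converges to an end $\eta$ with $(b_i|\eta)\ge i-k\ge|b_i|-2k$. Lifts with different limits differ at all large $i$, so there are at most $\delta^{2k}$ such ends. The last assertion follows by lifting paths of bounded length.
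\end{proof}

\subsection{Fields and cells}

Fix $k\ge0$ and put $U=X^k$. A \emph{pair} is a couple $(z,b)\in I^2$ with $b\prec Uz$, and a \emph{field} is a real function $g$ on pairs. It defines central elements $g_z=\sum_bg(z,b)\pi_b$ of $\End(Uz)$. Any family $x_w\in\End(UwY)$, $w\in I$, is extended to all objects $Y'$ by
$$x_{Y'}=\sum_{w\in I}\ \sum_{v\in\onb(w,Y')}(1\ot v\ot1)\,x_w\,(1\ot v^*\ot1).$$
The \emph{gradient} and the \emph{energy} of $g$ are
$$c(Y)_z=g_{zY}-g_z\ot1_Y\in\End(UzY),\qquad E(Y;z)=d(z)\Tr\big(c(Y)_z^2\big).$$
The gradient is natural in $Y$, so the energy is additive in $Y$. Moreover,
\begin{equation}\label{eq:cocycle}
c(YY')_z=c(Y)_z\ot1_{Y'}+c(Y')_{zY}.
\end{equation}

If $v$ runs over $\onb(w,zY)$, then the bent morphisms
$$\tilde v=\big(d(z)/d(w)\big)^{1/2}(v^*\ot1_{\bar Y})(1_z\ot\sigma_Y)$$
form a family $\onb(z,w\bar Y)$. Since $\sum_{z,v}\tilde v\tilde v^*=1$, we get for $H\in\End(YY')$ that
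\begin{equation}\label{eq:slide}
\sum_zd(z)\sum_{v\in\onb(w,zY)}(v^*\ot1)(1_z\ot H)(v\ot1)=d(w)\,1_w\ot(\Tr_Y\ot\id)(H).
\end{equation}

Two pairs $(z,b)$ and $(z',b')$ form a \emph{cell}, of \emph{mass}
$$m_Y(z,b,z',b')=d(z)\sum_{v\in\onb(z',zY)}\Tr\big((1_U\ot v^*)(\pi_b\ot1_Y)(1_U\ot v)\,\pi_{b'}\big)\ge0 .$$
The mass vanishes unless $z'\prec zY$ and $b'\prec bY$. Bending $v$ gives
$$m_Y(z,b,z',b')=m_{\bar Y}(z',b',z,b).$$
Taking partial traces and using this symmetry, we find
\begin{equation}\label{eq:marg}
\begin{gathered}
\sum_{b'}m_Y=d(b)d(z')N_{Uz}^bN_{zY}^{z'},\qquad
\sum_{z'}m_Y=d(z)d(b')N_{Uz}^bN_{bY}^{b'},\\
\sum_{b}m_Y=d(z)d(b')N_{Uz'}^{b'}N_{zY}^{z'}.
\end{gathered}
\end{equation}
Expanding $g_{zY}$ and $g_z\ot1$ in their defining projections yields
\begin{equation}\label{eq:energy}
E(Y;z)=\sum_{b,z',b'}m_Y(z,b,z',b')\big(g(z',b')-g(z,b)\big)^2 .
\end{equation}

\section{The Green function is flat along tubes}

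Consider the random walk $P(z,z')=N_{zX}^{z'}d(z')/(\delta d(z))$. Note that $P(z,z')\ge\delta^{-2}$ if $z\sim z'$. Let $G(z)$ be the expectation of $2^{-t}$, where $t\le\infty$ is the time at which the walk from $z$ first hits $1$. Then $G(1)=1$, $G(z)\le2^{-|z|}$, and $PG=2G$ away from $1$. The function $G$ is proportional to
$$\sum_n2^{-n}P^n(z,1)=d(z)^{-1}\sum_n(2\delta)^{-n}N_{X^n}^{z},$$
so $G(\bar z)=G(z)$.

Put $f=-\log_2G$ and fix an integer $\Lambda\ge\log_2(2\delta^2)$. Then $f$ is $\Lambda$-Lipschitz. Let $z,z'\in I$ and $l=(z|z')$. The walk from $z'$ needs at least $|z'|-l$ steps to reach length $l$, and it is then within $|z|-l+\kappa$ of $z$. Therefore,
\begin{equation}\label{eq:f}
f(z')-f(z)\ge(|z'|-l)-\Lambda(|z|-l+\kappa).
\end{equation}
The field $\beta(z,b)=f(b)-f(z)$ is bounded by $k\Lambda$, because $f(\bar z)=f(z)$. We denote its energy by $E_\beta$.

\begin{prop}\label{prop:flat}
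Fix $k$ and an end $\xi$. There is a finite set $\Sigma\subset\mathbb R$ such that, as $z\to\infty$ in any tube $T_r(\xi)$,
$$E_\beta(X;z)/d(z)^2\to0\quad\text{and}\quad\max_{b\prec Uz}\operatorname{dist}(\beta(z,b),\Sigma)\to0 .$$
\end{prop}

\begin{proof}
Put $K(z,b)=G(b)/G(z)$, which stays in a compact subset of $(0,\infty)$. Consider the probability measure $\nu_z(b)=N_{Uz}^bd(b)/(d(U)d(z))$ and the moments $u_j(z)=\sum_b\nu_z(b)K(z,b)^j$, $j\ge1$. The Markov chain
$$\tilde P(z,z')=P(z,z')\frac{G(z')}{2G(z)}\qquad(z\ne1)$$
reaches $1$ almost surely, by the definition of $G$. Its transition probabilities along edges are at least some $\varepsilon>0$.

For $|z|>k$, choose $(b,z',b')$ at random with probability
$$\frac{m_X(z,b,z',b')}{\delta\,d(U)\,d(z)^2}\cdot\frac{G(z')}{2G(z)} .$$
By \eqref{eq:marg}, the law of $(b,z')$ is $\nu_z(b)\tilde P(z,z')$ and the law of $(z',b')$ is $\tilde P(z,z')\nu_{z'}(b')$. Also by \eqref{eq:marg}, the conditional expectation of $K(z',b')$ given $b$ is $PG(b)/(2G(z))=K(z,b)$. Hence $\tilde Pu_j(z)\ge u_j(z)$, and
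$$V(z):=\mathbb E\big(K(z',b')-K(z,b)\big)^2=\tilde Pu_2(z)-u_2(z).$$

Run the chain from a vertex $y$ until it enters $\{|z|\le k\}$. The expected sum of $V$ along the trajectory is at most $\sup u_2$. Let $z\in T_r(\xi)$ be far from $1$ and put $n=(z|\xi)$. If $y\in A_n(\xi)$, the chain passes through $S_n(\xi)$, so it visits $z$ with probability at least $\varepsilon^{r+\kappa}$. Letting $y\to\xi$, we see that $V$ is summable on the tube. This proves the first limit.

By optional stopping, $u_j\le\max_{S_n(\xi)}u_j$ on $A_n(\xi)$ for $n>k$. So these maxima decrease with $n$. For $z\sim z'$, the two laws above give $|u_j(z')-u_j(z)|\le C_jV(z)^{1/2}$. Hence $u_j$ converges along every tube around $\xi$ to $\lim_n\max_{S_n(\xi)}u_j$. The law of $K(z,\cdot)$ under $\nu_z$ therefore converges weakly. All of its atoms have mass at least $d(U)^{-2}$. So the limit has finite support, and the atoms approach that support.
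\end{proof}

Given a pair $(z,b)$ and $z'\sim z$, we have $\sum_{b'}m_X\ge d(z)^2/(\delta d(U))$. So by \eqref{eq:energy} there is a pair $(z',b')$ with $b'\sim b$ and
$$\big(\beta(z',b')-\beta(z,b)\big)^2\le\delta\, d(U)E_\beta(X;z)/d(z)^2 .$$
Suppose now that $(z_n,b_n)$ are pairs with $z_n\to\infty$ in a narrow set. It follows that paths of bounded length from $z_n$ have lifts from $b_n$ along which $\beta$ varies by $o(1)$. We call these \emph{flat lifts}.

Put $r_0=2\Lambda\kappa+\kappa+1$. The point of the next lemma is that the bound does not depend on $k$.

\begin{lemma}\label{lem:tube}
If $b_n\in X^kT_r(\xi)$ and $b_n\to\eta$, then $\dep_\eta(b_n)\le r+r_0$ for large $n$.
\end{lemma}

\begin{proof}
After moving $b_n$ by at most $r+\kappa$, we may assume that $b_n\prec X^k\xi_{j_n}$. We must then bound the depth by $2\Lambda\kappa+1$.

Take a flat lift of the segment from $\xi_{j_n}$ to $\xi_{j_n+4k+1}$, going from $b_n$ to some $b_n'$. By \eqref{eq:f}, for large $n$ we have $f\ge f(b_n)-\Lambda\kappa-1$ on this lift. Lemma \ref{lem:narrow} gives $(b_n'|\eta)\ge|b_n'|-2k>|b_n|$ for large $n$. Hence $(b_n|b_n')=l$, where $l=(b_n|\eta)$. So the lift has a first vertex $a$ of length $l$, and $(a|b_n)=l$. By \eqref{eq:f},
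$$|b_n|-l-\Lambda\kappa\le f(b_n)-f(a)\le\Lambda\kappa+1 .\qedhere$$
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $(z_n,b_n)$ and $(z_n',b_n')$ be pairs with $\rho(z_n,z_n')\le C$ and $\rho(b_n,b_n')\le C$. If $z_n\to\xi$ and $\dep_\xi(z_n)=2C+r_0+1$, then $\beta(z_n,b_n)-\beta(z_n',b_n')\to0$.
\end{lemma}

\begin{proof}
Using a flat lift, we may assume that $z_n'=z_n$ and $\rho(b_n,b_n')\le2C$. Suppose that the conclusion fails. After passing to a subsequence and possibly exchanging $b_n$ and $b_n'$, we have $f(b_n')-f(b_n)\to-t<0$ and $b_n\to\eta$ for some end $\eta$. By Lemma \ref{lem:narrow}, $\dep_\eta(b_n)$ is bounded by some $D$.

Put $x_n^0=b_n$ and $x_n^1=b_n'$. We construct sequences $(x^i_n)_n$, $i\ge1$, such that
$$x_n^i\prec X^{2k}x_n^{i-1},\qquad\rho(x_n^{i-1},x_n^i)\le2C,\qquad f(x_n^i)-f(x_n^{i-1})\to-t .$$
Given $x_n^i$, regard $(x_n^{i-1},x_n^i)$ as a pair for $X^{2k}$. Take a flat lift, starting at $x_n^i$, of a geodesic from $x_n^{i-1}$ to $x_n^i$. Its endpoint is $x_n^{i+1}$.

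Choose $j$ with $jt>\Lambda(D+\kappa)$ and put $l=(b_n|\eta)$. By \eqref{eq:f} we have $f\ge f(b_n)-\Lambda(D+\kappa)$ on $A_l(\eta)$. Hence $x_n^j\notin A_l(\eta)$ for large $n$. Some $x_n^i$ with $i\le j$ is then within $2C$ of $S_l(\eta)$, so $z_n\in X^{k+2kj}T_{2C}(\eta)$. Lemma \ref{lem:tube} gives $\dep_\xi(z_n)\le2C+r_0$ for large $n$, a contradiction.
\end{proof}

\section{The objects without cuts form a narrow set}

\begin{defi}
Fix $R\ge1$. A \emph{cut} of $y\in I$ is a couple $(p,s)\in I^2$ with
$$y\prec ps,\qquad|p|,|s|\ge R,\qquad(\bar p|s)<R .$$
For $L\ge R$, let $D(L)$ be the set of $y$ that have no cut with $|p|,|s|\ge L$.
\end{defi}

The sets $D(L)$ increase with $L$ and are stable under conjugation. A cut satisfies $|y|\ge\rho(\bar p,s)>|p|+|s|-2R$.

\begin{lemma}\label{lem:cuts}
\begin{enumerate}
\item We have $X^jD(L)X^j\subset D(L+2j)$.
\item Let $(p,s)$ be a cut of $y$ with $|s|\ge3R$. Let $y'\prec yt$ with $t\in I$ and $|y'|\ge|y|+|t|-2R$. Then $y'$ has a cut $(p,s')$ with $|s|+|t|-4R<|s'|\le|s|+|t|$. The mirror statement holds for $y'\prec ty$.
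\item If $\xi$ is a limit end of $D(L)$, then each tube around $\xi$ lies in some $D(L')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(p,s)$ be a cut of $y$ with $|s|\ge L+j$, and let $y'\prec yX^j$. Then $y'\prec ps'$ with $\rho(s,s')\le j$. Since $(s|s')\ge L$, this is a cut with $|s'|\ge L$. The left side is treated in the same way.

(2) Choose $s'\prec st$ with $y'\prec ps'$. Then $|s'|\ge|y'|-|p|>|s|+|t|-4R$. By \eqref{eq:tree}, $(s|s')>|s|-2R\ge R$. So $(p,s')$ is a cut.

(3) By (2), the prefixes of elements of $D(L)$ lie in $D(L+4R)$. Each $S_n(\xi)$ contains such a prefix, and we conclude by (1).
\end{proof}

\begin{prop}\label{prop:narrow}
One can choose $R$ such that $D(L)$ is narrow for every $L\ge R$.
\end{prop}

\begin{proof}
Say that $x$ is a \emph{subword} of $y$ with \emph{margins} $(i,j)$ if $y\prec X^ixX^j$ and $|y|=|x|+i+j$. A subword of a subword is a subword. By decomposing tensor products, we see that $y$ has subwords with any margins of sum at most $|y|$. Likewise, one can pass from $y$ to a given subword through an intermediate subword with any smaller margins.

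An \emph{$h$-splitting} of $y$ is a couple $(p,s)$ with $y\prec ps$ and
$$h=(\bar p|s)<|y|-\max(|p|,|s|).$$
Given one, let $y'\prec yX$ with $|y'|=|y|+1$, and choose $s'\sim s$ with $y'\prec ps'$. Both $s$ and $s'$ have length at least $|y|-|p|>h$, so $(\bar p|s')=h$. Moreover $|y'|-|s'|\ge|y|-|s|$ and $|y'|-|p|=|y|-|p|+1$. Iterating this on both sides gives the following.
\begin{itemize}
\item[$(*)$] If a subword of $y$ with both margins at least $L$ has an $h$-splitting, then $y$ has an $h$-splitting with $|p|,|s|>L$.
\end{itemize}
Let $Z$ be the set of elements with no splitting. Let $Z'$ be the set of elements that are subwords of elements of $Z$ with both margins arbitrarily large. Both sets are stable under conjugation and under taking subwords. Let $\Xi$ be the set of limit ends of $Z'$, and write $T_r(\Xi)=\bigcup_{\alpha\in\Xi}T_r(\alpha)$.

\emph{Step 1: $\Xi$ and $Z'\setminus T_0(\Xi)$ are finite.}
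Put $k=r_0+1$. We first observe that if $s_n\to\alpha$, $x_n\to\alpha'$, $x_n\prec X^ks_n$ and $|x_n|=|s_n|+k$, then
\begin{equation}\label{eq:expand}
(x_n|\alpha')>(s_n|\alpha)\quad\text{for large }n.
\end{equation}
Indeed, follow a geodesic from $s_n$ towards $1$ down to length $j=(s_n|\alpha)$, where it meets $T_0(\alpha)$. Lift it to a path from $x_n$ to some $a_n\in X^kT_0(\alpha)$. As $|a_n|\le j+k$, the lift descends at every step. So $a_n$ is a prefix of $x_n$ of length $j+k$, and $a_n\to\alpha'$. Lemma \ref{lem:tube} gives $(a_n|\alpha')\ge j+1$, which proves \eqref{eq:expand}.

Suppose that Step 1 fails. Then there are $s_n\in Z'$ converging to an end $\alpha$ with $(s_n|\alpha)<l_n:=|s_n|$. (If $\Xi$ is infinite, take for $\alpha$ an accumulation point of $\Xi$.) Choose $y_n\in Z$ having $s_n$ as a subword with margins $(l_n+k,0)$, and choose $p_n$ of length $l_n$ with $y_n\prec p_nX^ks_n$. There are $x_n\prec X^ks_n$ and $q_n\prec p_nX^k$ with $y_n\prec p_nx_n$ and $y_n\prec q_ns_n$. Both have length $l_n+k$. Since $y_n\in Z$,
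$$(\bar p_n|x_n)\ge l_n\quad\text{and}\quad(\bar q_n|s_n)\ge l_n .$$
Pass to a subsequence along which $\bar p_n\to\alpha'$. Then $x_n\to\alpha'$ and $\bar q_n\to\alpha$. By \eqref{eq:expand} we get $(\bar p_n|\alpha')>(s_n|\alpha)$. By \eqref{eq:expand} applied to $\bar q_n\prec X^k\bar p_n$, we get $(\bar q_n|\alpha)>(\bar p_n|\alpha')$. Thus $(\bar q_n|\alpha)$ and $(\bar q_n|s_n)$ both exceed $(s_n|\alpha)$, which is impossible.

\emph{Step 2: there is $n$ such that $y\in T_{r_0}(\Xi)$ whenever $|y|\ge n$ and all subwords of $y$ of length $n$ lie in $Z'$.}
Every $S_j(\alpha)$ with $\alpha\in\Xi$ meets $Z'$. So the conjugates of the elements of $T_{r_0+1}(\Xi)$ lie in $X^{r_0+1+\kappa}Z'$. By Step 1 and Lemma \ref{lem:tube}, any large enough $n$ has the following two properties.
\begin{itemize}
\item The elements of $Z'$ of length $n$ lie in $T_0(\Xi)$.
\item If $\bar y\in T_{r_0+1}(\Xi)$ and $(y|\alpha)\ge n-r_0$ for some $\alpha\in\Xi$, then $y\in T_{r_0}(\alpha)$.
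\end{itemize}
We argue by induction on $|y|$. The first property settles the case $|y|=n$. If $|y|>n$, then $y$ and $\bar y$ have prefixes of length $|y|-1$ in $T_{r_0}(\Xi)$, and the second property applies.

\emph{Step 3.}
Only finitely many elements have length $n$. So there is $M$ such that $Z'$ contains every element of length $n$ that is a subword of an element of $Z$ with margins $(M,M)$. Put $R=n+2M$.

Let $y\in D(L)$ with $|y|\ge2L+R$. By $(*)$, its subwords of length $R$ with both margins at least $L$ lie in $Z$. Hence Step 2 applies to a subword of $y$ with margins $(L+M,L+M)$. Therefore $y\in X^{L+M}T_{r_0}(\Xi)X^{L+M}$, which is narrow by Lemma \ref{lem:narrow}.
\end{proof}

We fix such an $R$ for the rest of the paper.

\section{Fields of linear energy give cp-multipliers}

Let $Y$ be an object, and write $\sigma=\sigma_Y$ and $\tau=\tau_Y$. The one-click rotation of $H\in\End(Y\bar Y)$ is
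$$\hat H=(1_{\bar YY}\ot\tau^*)(1_{\bar Y}\ot H\ot1_Y)(\tau\ot1_{\bar YY})\in\End(\bar YY).$$
It is unitary for the inner products given by $\Tr$. The rotation by a half turn, written $H\mapsto H^\vee$, preserves positivity. For $\varphi:I\to\mathbb C$, put $\varphi_Y=\sum_y\varphi(y)\pi_y\in\End(\bar YY)$.

By \cite[Lemma 3.7]{PV}, $\varphi$ is a \emph{cp-multiplier} if and only if, for every $Y$, the element $\varphi_Y$ belongs to the closed cone $\{\hat H:H\ge0\}$. This cone contains $1=\widehat{\sigma\sigma^*}$. It is stable under products, since $\hat H_1\hat H_2$ is the rotation of $(1\ot\tau^*\ot1)(H_1\ot H_2)(1\ot\tau\ot1)$. This is the Schur product theorem of \cite{Liu}.

\begin{defi}[{\cite[Definition 5.1]{PV}}]
The category $\Cat$ has the \emph{Haagerup property} if the constant function $1$ is a pointwise limit of cp-multipliers that vanish at infinity.
\end{defi}

Let $g$ be a field with values in $\{0,1\}$, and put $\En_n=\sum_{|z|\le n}E(X;z)$. We say that $g$ has \emph{linear energy} if $\En_n=O(n)$. We assume this throughout the section.

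Call a function $h$ on $I$ \emph{dominated} if $|h(z)|\le C\sum_{\rho(z,w)\le j}E(X;w)$ for some $C$ and $j$. By \eqref{eq:cocycle}, each $E(Y;\cdot)$ is dominated. If $(\En_n)$ is bounded, put $\int h=\sum_zh(z)$. Otherwise, subexponential growth provides $n_i\to\infty$ with $\En_{n_i+i}/\En_{n_i-i}\to1$. We then fix a free ultrafilter $\omega$ and put
$$\int h=\lim_{i\to\omega}\ \En_{n_i}^{-1}\sum_{|z|\le n_i}h(z).$$

In both cases $\int$ is a positive linear functional on dominated functions, and it satisfies the following \emph{exchange rule}. If $h(z,w)$ vanishes when $\rho(z,w)$ is large and $z\mapsto\sum_w|h(z,w)|$ is dominated, then
$$\int_z\sum_wh(z,w)=\int_w\sum_zh(z,w).$$
Indeed, the two sums truncated at $n$ differ by $O(\En_{n+j}-\En_{n-j})$ for a fixed $j$.

For $y\in I$ and $W\subset I$, define
$$\psi_W(y)=\frac1{d(y)}\int_z1_W(z)E(y;z),\qquad\psi=\psi_I .$$
The symmetry of the masses, \eqref{eq:energy} and the exchange rule give $\psi(\bar y)=\psi(y)$.

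\begin{prop}\label{prop:cp}
For every $t>0$, the function $\exp(-t\psi)$ is a cp-multiplier.
\end{prop}

\begin{proof}
Fix $Y$. We first show that $\Tr(\psi_Y\hat H)\le0$ when $H\ge0$ and $H\sigma=0$. We omit identity morphisms on the left. Put $B_1=c(\bar Y)_z\ot1_Y$ and $B_2=c(Y)_{z\bar Y}$. By naturality and \eqref{eq:cocycle}, $B_1+B_2$ commutes with $\hat H$, and
$$\Tr(\psi_Y\hat H)=\int_zd(z)\Tr\big((B_1+B_2)^2\hat H\big).$$
Both partial traces of $\hat H$ vanish, because $H\sigma=0$ and $\sigma^*H=0$. So $B_1^2$ contributes nothing. Neither does $B_2^2$, by \eqref{eq:slide} and the exchange rule. Since $B_1+B_2$ commutes with $\hat H$, the two cross terms are equal.

Put $\eta_w=\sigma^*(c(Y)_w\ot1_{\bar Y}):UwY\bar Y\to Uw$. For $v\in\onb(w,z\bar Y)$ and $\lambda=(d(w)/d(z))^{1/2}$, we have
$$v=\lambda(\tilde v^*\ot1)\sigma,\qquad v^*c(\bar Y)_z=g_wv^*-v^*(g_z\ot1)=-\lambda\,\eta_w(\tilde v\ot1).$$
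Use these identities together with $\sum_{z,v}\tilde v\tilde v^*=1$. The part of $\sum_zd(z)\Tr(B_2B_1\hat H)$ coming from a given $w\prec z\bar Y$ is then
\begin{align*}
&\sum_{z,v}d(z)\Tr\Big(c(Y)_w\big(v^*c(\bar Y)_z\ot1_Y\big)\hat H(v\ot1_Y)\Big)\\
&\qquad=-d(w)\Tr\Big(c(Y)_w(\eta_w\ot1_Y)(1_Y\ot\hat H)(\sigma\ot1_Y)\Big)
=-d(w)\Tr\big(\eta_wH^\vee\eta_w^*\big).
\end{align*}
The last step uses the isotopy $(1_Y\ot\hat H)(\sigma\ot1_Y)=(H^\vee\ot1_Y)(1_Y\ot\tau)$. The result is nonpositive, and the exchange rule proves the claim.

Now write $\psi_Y=\hat F$. As $\psi$ is real and $\psi(\bar y)=\psi(y)$, the element $F$ is self-adjoint. Put $Q=1-\sigma\sigma^*/d(Y)$. By the claim, $F_0=-QFQ$ is positive. We can write
$$F+F_0=(a\ot1)\sigma\sigma^*+\sigma\sigma^*(a^*\ot1)$$
for some $a\in\End(Y)$. Thus $\psi_Y+\hat F_0=1\ot a+(a^*)^\vee\ot1$. Since $\psi_Y$ is central,
$$\exp(-t\psi_Y)=\exp(t\hat F_0)\,\big(\exp(-ta^*)^\vee\ot\exp(-ta)\big).$$
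The last factor is the rotation of $(\exp(-ta)\ot1)\sigma\sigma^*(\exp(-ta)\ot1)^*$. Hence both factors lie in the cone, and so does their product.
\end{proof}

\begin{lemma}\label{lem:lip}
If $a,y\in I$ and $b\prec ay$, then
$$\big|\psi_W(b)^{1/2}-\psi_W(a)^{1/2}\big|\le\psi_{Wa}(y)^{1/2}.$$
In particular, $\psi^{1/2}$ is Lipschitz.
\end{lemma}

\begin{proof}
Let $\pi\in\End(ay)$ be the projection onto one copy of $b$. By \eqref{eq:cocycle},
$$c(ay)_z(1\ot\pi)=(c(a)_z\ot1)(1\ot\pi)+c(y)_{za}(1\ot\pi).$$
Consider the seminorm given by $\|x\|^2=\int_z1_W(z)d(z)\Tr(x_z^*x_z)$. The two partial traces of $\pi$ are $d(b)/d(a)$ and $d(b)/d(y)$. So the left side has squared seminorm $d(b)\psi_W(b)$, and the first term on the right has squared seminorm $d(b)\psi_W(a)$. In the last term, the summands $w\prec za$ lie in $Wa$. Replace the condition $z\in W$ by $w\in Wa$, then apply the exchange rule and \eqref{eq:slide}. This bounds its squared seminorm by $d(b)\psi_{Wa}(y)$.
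\end{proof}

\begin{lemma}\label{lem:piece}
Suppose that $E(X;\cdot)$ is supported in some $D(L)$. Then there is $C$ such that $\psi(p),\psi(s)\le2\psi(y)+C$ for every $y$ and every cut $(p,s)$ of $y$.
\end{lemma}

\begin{proof}
Put $W(s)=\{w:(\bar w|s)<R\}$. We claim that $\psi_{W(s)}(s)$ is bounded in $s$. We may assume $|s|\ge L$. Since $E(s;w)\le d(U)d(w)^2d(s)$, the finitely many $w$ with $|w|<L$ contribute a bounded amount.

Let $W'$ be the rest of $W(s)$, and let $(s_i)$ be a geodesic from $1$ to $s$. For $i\ge L$ and $w\in W'$, the couple $(w,s_i)$ is a cut of every summand of $ws_i$. So $W's_i$ does not meet $D(L)$, and $\psi_{W's_i}(x)=0$ for $x\prec X$. Lemma \ref{lem:lip} gives $\psi_{W'}(s)=\psi_{W'}(s_L)\le\max_{|x|=L}\psi(x)$. This proves the claim.

Let $(p,s)$ be a cut of $y$ and put $W=I\setminus W(s)$. Then $W\subset W(\bar p)$. Since $s\prec\bar py$, Lemma \ref{lem:lip} yields
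$$\psi(s)=\psi_W(s)+\psi_{W(s)}(s)\le2\psi(y)+2\psi_{W(\bar p)}(\bar p)+\psi_{W(s)}(s).$$
The bound for $p$ follows by conjugation.
\end{proof}

\section{Ends give fields of linear energy}

\begin{prop}\label{prop:field}
For every $k$ and every end $\xi$, there is a $\{0,1\}$-valued field $e$ of linear energy with the following properties.
\begin{enumerate}
\item Its energy $E(X;\cdot)$ is supported in a tube around $\xi$, and $E(X;z)/d(z)^2\to0$ as $z\to\infty$.
\item If $j$ is large and $\beta(\xi_j,b)\le-1$, then $e(\xi_j,b)=1$.
\item If $e(z,b)=1$, then some pair $(z',b')$ satisfies $\beta(z',b')<1$ and $|b'|-|z'|\ge|b|-|z|$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Construction.}
Take $\Sigma$ from Proposition \ref{prop:flat} and $\theta\in(-1,1)\setminus\Sigma$. Let $e^0$ be the indicator function of $\{\beta<\theta\}$. Put $C=4k+\kappa$ and $r=2C+r_0+1$. By Proposition \ref{prop:flat} and Lemma \ref{lem:rigid}, there is a set $A=A_{n_0}(\xi)$ with the following property: $e^0(z,b)=e^0(z',b')$ whenever $z,z'\in A$ have depth $r$ and $\rho(z,z'),\rho(b,b')\le C$.

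Consider the graph whose vertices are the pairs $(z,b)$ with $z\in A$ and $\dep_\xi(z)\ge r$. Two pairs are adjacent if both of their coordinates are. The number $(z|\xi)$ is constant on each component. Each component contains a pair of depth $r$, as one sees by lifting a geodesic from $z$ towards $1$.

Let $(z,b)$ and $(z',b')$ be two pairs of depth $r$ in the same component. Then $|z|=|z'|=(z|z')$ and $(b|b')\ge|z|-k$. By \eqref{eq:tree}, both distances are at most $C$. So $e^0$ takes a single value on the pairs of depth $r$ in a component, and we give $e$ this value on the whole component. We put $e=e^0$ on the other pairs with $z\in A$, and $e=0$ when $z\notin A$.

Property (2) is clear. Property (3) holds because $|b|-|z|$ does not decrease along a lift of a geodesic towards $1$.

For a cell $\gamma=(z,b,z',b')$, write $\gamma^*=(z',b',z,b)$ and
$$J(\gamma)=m_X(\gamma)\big(e(z',b')-e(z,b)\big)=-J(\gamma^*).$$
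Up to finitely many exceptions, $J(\gamma)\ne0$ forces $z,z'\in A\cap T_r(\xi)$, where $e=e^0$. Since $\theta\notin\Sigma$, there is $\varepsilon>0$ such that, again up to finitely many exceptions,
\begin{equation}\label{eq:gap}
J(\gamma)>0\quad\Longrightarrow\quad\beta(z,b)-\beta(z',b')\ge\varepsilon .
\end{equation}
Hence $E(X;z)\le\varepsilon^{-2}E_\beta(X;z)$ outside a finite set, and (1) follows.

\emph{The energy is linear.}
Fix $z$ and $b'\prec UzX$. By \eqref{eq:marg},
$$\sum_{b,z'}J(z,b,z',b')\in d(z)d(b')\,\mathbb Z .$$
This sum is at most $E(X;z)=o(d(z)^2)$ in absolute value, while $d(b')\ge d(z)/(\delta d(U))$. Hence it vanishes for all but finitely many $(z,b')$.

Put $\ell(\gamma)=f(z)+f(b')$. As $\ell$ depends only on $(z,b')$, the finite sum $\sum_{\ell(\gamma)\le t}J(\gamma)$ equals a constant $\Phi$ for large $t$. In this sum the cells with $\ell(\gamma^*)\le t$ cancel in pairs. Note that
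$$\ell(\gamma^*)-\ell(\gamma)=\beta(z,b)-\beta(z',b').$$
So by \eqref{eq:gap} the remaining terms are nonnegative for large $t$, and
$$\sum_{J(\gamma)>0,\ \ell(\gamma)\le t<\ell(\gamma^*)}m_X(\gamma)=\Phi .$$
Integrate in $t$ up to $\Lambda(2n+k+1)$, which bounds $\ell(\gamma^*)$ when $|z|\le n$. By \eqref{eq:gap}, the cells with $J(\gamma)>0$ and $|z|\le n$ have total mass $O(n)$. The involution $\gamma\mapsto\gamma^*$ gives the same bound for $J(\gamma)<0$. By \eqref{eq:energy}, $\En_n=O(n)$.
\end{proof}

\begin{prop}\label{prop:proper}
Let $\xi$ be an end such that each tube around $\xi$ lies in some $D(L)$. For a suitable $k$, the function $\psi$ associated to the field $e$ of Proposition \ref{prop:field} tends to infinity in every tube around $\xi$.
\end{prop}

\begin{proof}
Since $\psi^{1/2}$ is Lipschitz, it suffices to prove that $\max_{S_n(\xi)}\psi\to\infty$.

By Proposition \ref{prop:narrow}, the conjugates $\bar\xi_j$ of the vertices $\xi_j$ lie in finitely many tubes $T_{r_1}(\zeta)$. Put $C=2r_1+\kappa$ and $k=C+\Lambda(C+\kappa)+1$. Suppose that a pair satisfies $|b|\ge|z|+k-C$. Then $(\bar z|\bar b)\ge|z|-C$, and \eqref{eq:f} applied to $\bar z,\bar b$ gives $\beta(z,b)\ge1$. Properties (2) and (3) of $e$ therefore imply:
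\begin{itemize}
\item $e(z,b)=0$ whenever $|b|\ge|z|+k-C$;
\item $e(\xi_j,b)=1$ whenever $|b|=j-k$ and $j\ge j_0$, for some fixed $j_0\ge k$.
\end{itemize}

\emph{Case 1: $(\En_n)$ is bounded.}
Let $j_0\le j\le n$ be such that $\bar\xi_j$ and $y=\bar\xi_n$ lie in the same tube $T_{r_1}(\zeta)$. Put $z=\xi_j$. Then $\rho(\bar z,y)\le n-j+C$, so $y\prec\bar zz'$ for some $z'$ with $|z'|\le n-j+C$. Choose $b\prec Uz$ of length $j-k$.

If $m_y(z,b,z',b')>0$, then $b'\prec by$, so $|b'|\ge n-j+k\ge|z'|+k-C$. Thus $e(z',b')=0$ while $e(z,b)=1$. By \eqref{eq:energy} and \eqref{eq:marg},
$$E(y;z)\ge d(b)d(z')\ge d(z)d(z')/d(U)\ge d(y)/d(U).$$
There are finitely many tubes, so the number of admissible $j$ tends to infinity with $n$. Hence $\psi(\xi_n)=\psi(\bar\xi_n)\to\infty$.

\emph{Case 2: $(\En_n)$ is unbounded.}
Finite sets are now negligible for $\int$. Let $T$ be the support of $E(X;\cdot)$. Its conjugate is narrow. So there are $r$ and an end $\zeta$ such that $T\subset T_r(\xi)$ and such that
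$$T'=\{w\in T:\bar w\in T_r(\zeta)\}\quad\text{satisfies}\quad\int_w1_{T'}(w)E(X;w)>0 .$$
Choose $L$ with $T_{3r+\kappa}(\xi)\subset D(L)$. Put $W=D(L)$ and $u=\psi_W\le\psi$.

\emph{(a) The function $u$ is subharmonic.}
Write $c=c(X)_w$ and $e=e_w\ot1$, and put $\Delta_w=(\id\ot\Tr_X)(c)$. Since $c+e$ and $e$ are projections,
$$ece=-ec^2e\quad\text{and}\quad(1-e)c(1-e)=(1-e)c^2(1-e).$$
As $e_w$ is central in $\End(Uw)$, the element $\Delta_w$ is the partial trace of the sum of these two corners. Hence $d(w)\Tr(\Delta_w^2)\le\delta\|c\|^2E(X;w)$. Every nonzero projection in $\End(UwX)$ has trace at least $d(w)/(\delta d(U))$. So Proposition \ref{prop:field}(1) shows that $\|c\|\to0$ as $w\to\infty$, and therefore $\int_wd(w)\Tr(\Delta_w^2)=0$.

By \eqref{eq:cocycle},
$$E(yX;z)=\delta E(y;z)+\sum_wN_{zy}^w\frac{d(z)}{d(w)}E(X;w)+2d(z)\Tr\big(c(y)_z\Delta_{zy}\big).$$
Integrate over $z\in W$ and divide by $\delta d(y)$. The last term disappears by the Cauchy-Schwarz inequality, and the exchange rule gives
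\begin{equation}\label{eq:lap}
h(y):=Pu(y)-u(y)=\delta^{-1}\int_wE(X;w)\tr(\pi_{w,y})\ge0 .
\end{equation}
Here $\tr$ is the normalized trace of $\End(w\bar y)$, and $\pi_{w,y}$ is the projection onto the summands of $w\bar y$ that belong to $W$.

\emph{(b) We have $\inf_{T'}h>0$.}
Let $y,w\in T'$ with $|w|\ge|y|$. Then $(\bar y|\bar w)\ge|y|-r$, so $w\prec zy$ for some $z$ with $|z|\le|w|-|y|+2r+\kappa$. By \eqref{eq:tree}, $(z|w)\ge|z|-r-\kappa$. Also $(w|\xi)\ge|w|-r\ge|z|-3r-\kappa$. Hence $z\in W$, and $\pi_{w,y}\ne0$.

Let $\mathcal V\subset\End(w\bar y)$ be the span of the elements
$$(1_w\ot v_2^*)(v_1\ot1_{\bar y}),\qquad v_1\in\onb(w,wx),\quad v_2\in\onb(\bar y,x\bar y),\quad|x|\le2L .$$
These are contractions. They are mutually orthogonal for $\tr$, with squared $2$-norm $1/d(x)$, and there are at most $d(x)^2$ of them for each $x\in I$. By the Cauchy-Schwarz inequality, any $H\in\mathcal V$ satisfies
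$$\|H\|^2\le\tr(H^*H)\sum_{|x|\le2L}d(x)^3 .$$
In view of \eqref{eq:lap}, it is enough to show that $\pi_{w,y}\in\mathcal V$.

A summand of $w\bar y$ outside $W$ has a cut $(p,s)$ with $|p|,|s|\ge L$. Hence $1-\pi_{w,y}$ is a sum of elements $H^*H$ with $H:w\bar y\to ps$ for such couples $(p,s)$. By decomposing $\bar pw$, we write $H$ as a sum of nonzero terms
$$(1_p\ot H_2)(H_1\ot1_{\bar y}),\qquad H_1:w\to px,\quad H_2:x\bar y\to s,\quad x\in I .$$
Since $(\bar p|s)<R$, we have $(\bar p|x)<R$ or $(x|s)<R$. If $|x|\ge L$, then $(p,x)$ would be a cut of $w$, or $(\bar x,s)$ a cut of $\bar y$, with both lengths at least $L$. This contradicts $w,\bar y\in D(L)$. So $|x|<L$.

In each term of $H^*H$, the strands $w$ and $\bar y$ are therefore joined only by an object $\bar x'x$ with $|x|,|x'|<L$. Decomposing it shows that $H^*H\in\mathcal V$. As $1\in\mathcal V$, we get $\pi_{w,y}\in\mathcal V$.

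\emph{(c) If $y\notin W$ and $y'\sim y$, then $u(y')=u(y)$.}
Let $(p,s)$ be a cut of $y$ with $|p|,|s|\ge L$. Suppose that $z,w\in W$ and $w\prec zy$. There is $a\in I$ with $z\prec a\bar p$ and $w\prec as$. One of $(\bar a|\bar p)$ and $(\bar a|s)$ is less than $R$. So $|a|<L$, since otherwise $z$ or $w$ would have a forbidden cut. Hence $|w|<L+|s|$. Thus $Wy\cap T$ is finite, and $\psi_{Wy}(x)=0$ for $x\prec X$. Now apply Lemma \ref{lem:lip}.

\emph{(d) Conclusion.}
Write $A_n=A_n(\xi)$, $S_n=S_n(\xi)$ and $M_n=\max_{S_n}u$. As $W$ is narrow, for large $i$ the set $W\cap(A_i\setminus A_n)$ is finite for every $n>i$. Apply (c) along a geodesic towards $1$, until it meets $W\cup S_i$. This shows that $u$ takes finitely many values on $A_i\setminus A_n$. The maximum principle for the subharmonic function $u$ then gives
$$u\le\max(M_i,M_n)\quad\text{on }A_i\setminus A_n .$$
In particular $M_j\le\max(M_i,M_n)$ for $i\le j\le n$, so $(M_n)$ is eventually monotone.

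Suppose that its limit $M$ is finite. Then $M_i'=\sup_{A_i}u$ also tends to $M$. The function $v=M_i'-u$ is nonnegative on $A_i$ and satisfies $Pv=v-h$ on $A_{i+1}$. So for $y\in A_{i+1}$ we have $h(y)\le v(y)$, and $v(y')\le\delta^2v(y)$ if $y'\sim y$. Any $y\in T$ is within $r+\kappa$ of a vertex where $u=M_{(y|\xi)}$. Hence
$$\limsup_{y\to\infty,\ y\in T}h(y)\le\delta^{2(r+\kappa)}(M_i'-M).$$
Letting $i\to\infty$ contradicts (b), because $T'$ is infinite. Therefore $M_n\to\infty$.
\end{proof}

\section{Tree-like standard invariants have the Haagerup property}

Theorem \ref{theo:main} follows from the next statement by letting $t\to0$.

\begin{theo}
If the fusion graph of $\Cat$ is quasi-isometric to a tree, then there is a proper function $\Psi:I\to[0,\infty)$ such that $\exp(-t\Psi)$ is a cp-multiplier for every $t>0$.
\end{theo}

\begin{proof}
Let $A$ be one of the finitely many components of $\{|z|\ge R\}$. Its indicator function is a field for $k=0$, and its energy $E(X;\cdot)$ has finite support. The associated function is
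$$\psi^A(y)=\sum_{z,z'}\frac{d(z)d(z')}{d(y)}N_{zy}^{z'}\big(1_A(z)-1_A(z')\big)^2 .$$
If $(p,s)$ is a cut of $y$ and $s\in A$, then the term $(z,z')=(\bar p,s)$ is at least $1$. So $y$ has at most $\sum_A\psi^A(y)$ cuts.

By Proposition \ref{prop:narrow}, the set $D(4R)$ has finitely many limit ends $\xi$. Up to a finite set, it is contained in finitely many tubes around them. By Lemma \ref{lem:cuts}(3), Proposition \ref{prop:proper} applies to each such $\xi$ and provides a function $\psi^\xi$. The sum $\psi'=\sum_\xi\psi^\xi$ is proper on $D(4R)$. Put
$$\Psi=\psi'+\sum_A\psi^A .$$
By Proposition \ref{prop:cp}, $\exp(-t\Psi)$ is a product of cp-multipliers, hence a cp-multiplier.

Suppose that $\Psi(y)\le K$. We bound $|y|$ in terms of $K$, and may assume $y\ne1$. Consider the set formed by $0$, $|y|$, and the numbers $|p|$ for the cuts $(p,s)$ of $y$. There are at most $K$ cuts. So this set has consecutive elements $i<j\le|y|$ with $j-i\ge|y|/(K+1)$. If $i=0$, put $(p,s)=(1,y)$. Otherwise, let $(p,s)$ be a cut of $y$ with $|p|=i$.

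If $s$ has no cut $(x,t)$ with $|x|\ge4R$, put $x=s$. Then $x\in D(4R)$ and $|x|\ge j-i$.

Otherwise, choose such a cut $(x,t)$ with $|x|$ minimal. By Lemma \ref{lem:cuts}(2), $y$ has a cut $(p',t)$ with $i<|p'|\le i+|x|$. Hence $|x|\ge j-i$. Suppose that $x$ had a cut $(x_1,x_2)$ with both lengths at least $4R$. The same lemma would give a cut $(x_1,t')$ of $s$, with $|x_1|<|x|+2R-|x_2|<|x|$. This contradicts minimality, so again $x\in D(4R)$.

In both cases, at most two applications of Lemma \ref{lem:piece} give $\psi'(x)\le4K+C$, where $C$ does not depend on $y$. Since $\psi'$ is proper on $D(4R)$, this bounds $|x|$. It therefore bounds $|y|\le(K+1)|x|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:main}]
Let $N\subset M\subset M_1$ be the basic construction, and let $\Cat$ be the category of $M$-bimodules generated by $X=L^2(M_1)$. With the conventions of \cite{PV}, its irreducible objects are the even vertices of the principal graph. Two of them are adjacent in the fusion graph exactly when their distance in the principal graph is at most $2$. So the two graphs are quasi-isometric, and $\Cat$ has the Haagerup property by Theorem \ref{theo:main}. By \cite[Proposition 5.2]{PV}, this is equivalent to the Haagerup property of the standard invariant.
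\end{proof}

\end{document}
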